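\documentclass[reqno,a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Gap Lengths for Quasi-Periodic Potentials]{Gap Lengths as Coordinates for Quasi-Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Garnett and Trubowitz, the \emph{gap lengths} of a periodic Schr\"odinger operator can be prescribed freely, and they determine its spectrum. For quasi-periodic potentials the gap labels are dense, and the available inverse results concern small potentials.

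We prove a Garnett--Trubowitz theorem for two Diophantine frequencies with no smallness assumption. Every exponentially decaying sequence of lengths is realized by an analytic quasi-periodic potential whose Lyapunov exponent vanishes on the spectrum. For three or more frequencies this is true for small sequences and false in general. We also show that the spectrum of any reflectionless almost periodic operator depends on its gap lengths in a Lipschitz way, with an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a real, uniformly almost periodic function of mean zero, a \emph{potential} for short, and consider the operator
\[
 -\frac{d^2}{dx^2}+V \quad\text{on } L^2(\R).
\]
We write $E$ for its spectrum, $L$ for its Lyapunov exponent and $\rho$ for its rotation number, i.e.\ $\pi$ times the integrated density of states. The function $\rho$ is continuous and nondecreasing, vanishes to the left of $E$, and has $E$ as its set of points of increase. For $u>0$ let $\ell(u)$ be the length of $\rho^{-1}(u)$. This is the length of the gap with \emph{label} $u$, or zero if there is no such gap. The \emph{gap length problem} is to decide which functions $\ell$ come from potentials with given frequencies, and whether $\ell$ determines $E$. The positions of the gaps are not part of the data.

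The periodic case was solved by Garnett and Trubowitz \cite{GT84,GT87}, following the description of periodic spectra by Marchenko and Ostrovskii \cite{MO75}; see also \cite{KK97}. For $L^2$ potentials of a fixed period every square summable sequence of lengths occurs, it fixes the spectrum, and signed lengths are coordinates on the even potentials.

Much less is known for quasi-periodic potentials. Damanik and Goldstein \cite[Problem 3]{DG14} list, among the basic open problems, that of finding conditions for a set to be the spectrum of a potential with two frequencies. For \emph{small} analytic potentials with Diophantine frequencies there is a detailed theory. The spectrum is absolutely continuous \cite{El92}, the gaps decay exponentially \cite{DG14}, and all isospectral reflectionless potentials are analytic and quasi-periodic \cite{DGL17}. Closest to our subject is the recent work of Binder, Damanik, Goldstein and Luki\'c \cite{BDGL26}, who characterize the spectra of these small potentials in terms of their comb domains. The theory of Sodin and Yuditskii \cite{SY95} needs no smallness, but it starts from a given set $E$. We are not aware of earlier work which solves the gap length problem for a dense set of labels.

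\subsection*{Gap Lengths for Two Frequencies}
Let $\omega\in\R^d$, $d\ge2$, be rationally independent, and put $\T=\R/2\pi\Z$ and $|m|=\sum_j|m_j|$. We call $\omega$ \emph{Diophantine} if $|\langle m,\omega\rangle|\ge c|m|^{-\tau}$ for some $c,\tau>0$ and all $m\in\Z^d\setminus\{0\}$. By \cite{JM82} the possible labels of a potential $F(\omega x)$ with $F\in C(\T^d)$ are
\[
 u_m:=\tfrac12\langle m,\omega\rangle,\qquad m\in\M:=\{m\in\Z^d:\langle m,\omega\rangle>0\}.
\]
A potential \emph{has gap lengths} $(\ell_m)_{m\in\M}$ if $\ell(u_m)=\ell_m$ and $\ell$ vanishes elsewhere. It is \emph{reflectionless} if $L=0$ Lebesgue almost everywhere on $E$. A set $E$ is \emph{homogeneous} if $|E\cap(x-\varepsilon,x+\varepsilon)|\ge c\varepsilon$ for some $c>0$, all $x\in E$ and all $\varepsilon>0$. Dirichlet data are recalled in Section \ref{s:iso}.

\begin{thm}\label{thm:main}
Let $\omega\in\R^2$ be Diophantine, let $A,a>0$ be arbitrary, and let $0\le\ell_m\le Ae^{-a|m|}$. Denote by $\mathcal I$ the set of all reflectionless potentials with gap lengths $(\ell_m)$.
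\begin{enumerate}[(i)]
\item $\mathcal I$ is not empty, and each $V\in\mathcal I$ is of the form $F(\omega x)$ with $F$ real analytic on $\T^2$.
\item All $V\in\mathcal I$ have the same spectrum $E$. It is homogeneous and purely absolutely continuous, and $L=0$ everywhere on $E$.
\item The Dirichlet data map $\mathcal I$ bijectively onto a product of circles, one for each open gap. The even potentials in $\mathcal I$ correspond to the choices of one edge in each open gap.
\end{enumerate}
For Diophantine $\omega\in\R^d$ with $d\ge3$ the same holds provided that $A\le A_0(\omega,a)$, where $A_0>0$.
\end{thm}

Thus, for two frequencies, signed gap lengths are global coordinates on the even reflectionless potentials with exponentially small gaps. Since $\ell_m\le2\|V\|_\infty$, these potentials can be arbitrarily large.

Uniqueness of the spectrum requires no assumption on frequencies, regularity or decay. Let $\nu$ be the image under $\rho$ of Lebesgue measure on $(\min E,\infty)$. Its atoms have the masses $\ell(u)$, and $\nu((0,u))$ and $\nu((0,u])$ are the distances from $\min E$ to the two ends of $\rho^{-1}(u)$. We also put
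\[
 h(u):=\max\{L(x):\rho(x)=u\}.
\]

\begin{thm}\label{thm:unique}
Let $V,\tilde V$ be potentials and assume that $\tilde V$ is reflectionless.
\begin{enumerate}[(i)]
\item If $\ell\ge\tilde\ell$, then $h\ge\tilde h$.
\item If $V$ is reflectionless too, then
\[
 |\nu-\tilde\nu|\big((0,\infty)\big)\le 2\sum_{u>0}|\ell(u)-\tilde\ell(u)|,
\]
and $\ell=\tilde\ell$ implies $\rho=\tilde\rho$, $L=\tilde L$ and $E=\tilde E$.
\end{enumerate}
\end{thm}

The distinction between two and three frequencies in Theorem \ref{thm:main} is necessary.

\begin{thm}\label{thm:example}
Let $\omega\in\R^d$ be rationally independent and let $0<\gamma<d-1$. There is $A>0$ such that every potential with $\ell(u_m)\ge A\exp(-|m|^\gamma)$ for all $m\in\M$ satisfies $L(x)\ge1$ at some $x\in E$.
\end{thm}

The case $\gamma=1$ shows that for every $d\ge3$ and every Diophantine $\omega$ the restriction on $A$ cannot be dropped. For $d=2$ we see that $e^{-a|m|}$ cannot be replaced by $\exp(-|m|^\gamma)$ with $\gamma<1$, even if analyticity is given up. We do not determine the exact range of admissible lengths for $d\ge3$, and we do not construct potentials with positive Lyapunov exponent.

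\subsection*{Combs as Barriers}
The function $\rho+iL$ maps the upper half-plane conformally onto the region above the graph of $h$, the \emph{comb} of $V$. The gap lengths are the harmonic measures of its slits as seen from infinity. We may therefore regard the comb as a barrier for planar Brownian motion, with $\ell$ prescribing the mass stopped at each level $u$.

Loynes \cite{Lo70} compared two barriers in the Skorokhod embedding problem by separating the levels at which the first one is longer from the remaining levels; see Grass \cite[Section 4]{Gr23} for this argument in other phase spaces. We carry out this comparison with subharmonic functions, which allows for infinite mass and for an arbitrary boundary. For equally spaced slits, harmonic measure is already used in \cite{GT84}.

The obstacle to existence is shielding. A slit between two tall neighbours at distance $w$ must reach to within about $w\log(1/\ell_m)$ of their tips in order to collect the mass $\ell_m$. Labels with $|m|\le N$ are typically $N^{1-d}$ apart, so the heights are allowed to drop by about $N^{2-d}$ when $N$ is doubled. The sum of these drops diverges precisely when $d=2$. Proposition \ref{prp:heights} and Section \ref{s:example} make the two sides of this heuristic rigorous.

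\subsection*{Outline of the Article}
Section \ref{s:combs} collects the facts on combs that we need. In Section \ref{s:existence} we construct potentials with given gap lengths as limits of finite-gap potentials. Section \ref{s:uniqueness} contains the proof of Theorem \ref{thm:unique}, the remaining part of the proof of Theorem \ref{thm:main}, and the example behind Theorem \ref{thm:example}.

\section{Quasimomenta and Combs}\label{s:combs}
We write $z=x+iy$ for points of the upper half-plane $\C_+$ and $p=u+iv$ for points of the image plane, and we put $Q:=\{u>0,\ v>0\}$. The positive constants $c$ and $C$ may change from line to line.

\subsection{The Quasimomentum}
For $z\in\C_+$ let $\psi_\pm$ be the solutions of $-\psi''+V\psi=z\psi$ that decay at $\pm\infty$, and let $w_\pm=\psi_\pm'/\psi_\pm$. The function $w_+$ is almost periodic and has positive imaginary part. Denoting mean values by $\langle\cdot\rangle$, we define the \emph{quasimomentum} $\kappa(z):=-i\langle w_+\rangle$. The following facts are standard, see \cite{JM82,CS83}.
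\begin{enumerate}[(Q1)]
\item $\kappa:\C_+\to Q$ is holomorphic and $\Re\kappa'>0$.
\item $\Re\kappa$ extends continuously to $\R$ with boundary values $\rho$. We have $\Im\kappa=L$, the function $L$ is upper semicontinuous on $\C_+\cup\R$, and $L(x+iy)\to L(x)$ as $y\downarrow0$.
\item If $\|V-\tilde V\|_\infty\le\varepsilon$, then $\rho(x-\varepsilon)\le\tilde\rho(x)\le\rho(x+\varepsilon)$. Uniform convergence of potentials implies locally uniform convergence of their quasimomenta.
\end{enumerate}

\begin{lem}\label{lem:asymptotics}
There is $C=C(V)$ such that $|\kappa(z)^2-z|\le C/(1+(\Im\kappa(z))^2)$ on $\C_+$.
\end{lem}

\begin{proof}
Let $B=\max(1,\|V\|_\infty)$ and $k=\sqrt z=k_1+ik_2\in Q$. The Riccati equation $w_+'+w_+^2=V-k^2$ gives
\[
 \big(\log(w_++ik)\big)'=\frac V{w_++ik}-(w_+-ik).
\]
Taking means and using $|w_++ik|\ge k_1$, we get $|\kappa-k|\le B/k_1$. This proves the claim for $k_1\ge1$, $k_2^2\le2B$. The region $k_1\le 1$, $k_2^2\le 2B$ is bounded, and $\kappa$ is bounded there by (Q2).

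For $k_2^2\ge2B$ the map
\[
 \eta\mapsto-\int_0^\infty e^{2ikt}(V-\eta^2)(\cdot+t)\,dt
\]
is a contraction of the ball $\|\eta\|_\infty\le B/k_2$. Its fixed point solves $\eta'+2ik\eta+\eta^2=V$ and satisfies $\Re(ik+\eta)\le-k_2/2$. Hence $w_+=ik+\eta$. Taking means yields $\kappa^2-z=\langle\eta^2\rangle-\langle\eta\rangle^2$, which has modulus at most $2B^2/k_2^2$. As $\Im\kappa\le2k_2$, the claim follows.
\end{proof}

\subsection{Combs}
\begin{dfn}[comb]
The \emph{comb} of $V$ is $\Omega:=\{u+iv:u>0,\ v>h(u)\}$.
\end{dfn}

The first assertion of the next lemma is well known in several forms, cf.\ \cite{JM82,HR12}. We include a proof because we assume no regularity of $L$.

\begin{lem}\label{lem:comb}
The quasimomentum maps $\C_+$ conformally onto $\Omega$. Define $Y:=\Im\kappa^{-1}$ on $\Omega$ and $Y:=0$ on $\C\setminus\Omega$. Then $Y$ is continuous and subharmonic on $\C$, and
\begin{equation}\label{eq:decay}
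 |Y-2uv|\le \frac{C(V)}{1+v^2}\quad\text{on }Q.
\end{equation}
The measure $\Delta Y$ is the image of Lebesgue measure under $x\mapsto\rho(x)+iL(x)$. In particular its restriction to $\{u>0\}$ is carried by $\{0\le v\le h(u)\}$ and projects to $\nu$ on the $u$-axis.
\end{lem}

\begin{proof}
By (Q1) and Lemma \ref{lem:asymptotics}, the map $x\mapsto\Re\kappa(x+iy)$ increases strictly from $0$ to $\infty$. So each level set $\{\Re\kappa=u\}$ is a graph over $y\in(0,\infty)$. Along this graph $dy/dv=\Re(1/\kappa')>0$, and $v$ increases from some value $h^*(u)\ge 0$ to $\infty$. Thus $\kappa$ maps $\C_+$ bijectively onto $\{u>0,\ v>h^*(u)\}$.

As $y\downarrow0$ the graph stays bounded and accumulates only in $\rho^{-1}(u)$, so $h^*\le h$ by semicontinuity. For real $x$ the point $\lim_{y\downarrow0}\kappa(x+iy)$ cannot belong to $\kappa(\C_+)$, since $\kappa^{-1}$ is continuous there. Hence $h\le h^*$.

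If $p_n\in\Omega$ tends to $p\notin\Omega$, then $\kappa^{-1}(p_n)$ is bounded and has no cluster point in $\C_+$. Therefore $Y$ is continuous. It is nonnegative and harmonic where it is positive, so it is subharmonic. On $\Omega$ the bound \eqref{eq:decay} follows from Lemma \ref{lem:asymptotics}. It extends to $v=h(u)$ by continuity, and then to $v<h(u)$ by monotonicity.

Finally, for $\varphi\in C_c^\infty(\C)$ the function $\varphi\circ\kappa$ has bounded support, and
\[
 \iint(Y-\varepsilon)^+\Delta\varphi=\iint_{y>\varepsilon}(y-\varepsilon)\,\Delta(\varphi\circ\kappa)=\int_\R\varphi(\kappa(x+i\varepsilon))\,dx .
\]
Letting $\varepsilon\downarrow0$ identifies $\Delta Y$.
\end{proof}

\subsection{Comparison Principles}
Part (c) below is due to de la Vall\'ee Poussin and Grishin, see \cite{Fu92}.

\begin{lem}\label{lem:tools}
\begin{enumerate}[(a)]
\item If two combs satisfy $\Omega+i\varepsilon\subseteq\tilde\Omega$ with $\varepsilon\ge0$, then $Y(\cdot-i\varepsilon)\le\tilde Y$. In particular $2u(v-\sup h)\le Y\le2uv$ on $Q$.
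\item If a Borel set $\Gamma\subseteq\C\setminus\Omega$ has harmonic measure $\alpha$ at $p\in\Omega$, then $\Delta Y(\Gamma)\ge\pi\alpha Y(p)$.
\item If $Y_1\ge Y_2$ are continuous and subharmonic, then $\Delta Y_1\ge\Delta Y_2$ on the set $\{Y_1=Y_2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The function $Y(\cdot-i\varepsilon)-\tilde Y$ is harmonic on $\Omega+i\varepsilon$, bounded above by \eqref{eq:decay}, and nonpositive at all finite boundary points. Hence it is nonpositive. For the last assertion compare with $V=0$, whose comb is $Q$.

(b) The Poisson kernel of $\C_+$ at $\kappa^{-1}(p)$ is at most $1/(\pi Y(p))$.

(c) Let $\sigma=\Delta(Y_1-Y_2)$. By differentiation of measures, $\sigma^-$-almost every $p$ has the property that all small discs centred at $p$ have negative $\sigma$-measure. By Jensen's formula the small circular means of $Y_1-Y_2\ge 0$ are then smaller than its value at $p$. So this value is not zero.
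\end{proof}

\section{Prescribing the Gap Lengths}\label{s:existence}
Throughout this section $\omega$ is Diophantine. For $t\ge1$ let
\[
 \delta(t):=\min\Big(1,\ \min_{0<|n|\le2t}\tfrac12|\langle n,\omega\rangle|\Big).
\]
This function is nonincreasing, and $\delta(t)\ge ct^{-\tau}$. The labels $u_m$ with $|m|\le t$ have distance at least $\delta(t)$ from each other and from $0$.

\subsection{Finitely Many Gaps}
A \emph{finite comb} is obtained by removing from $Q$ the slits $\{u_m\}\times[0,h_m]$, where $m$ runs through a finite set $S\subseteq\M$. We recall its relation to finite-gap potentials \cite{IM75,BBEIM94}. By the Schwarz--Christoffel formula there is a conformal map $\kappa$ of $\C_+$ onto this domain with $\kappa(z)^2=z+o(1)$ at infinity. The preimages of the slits of positive height are the gaps of a finite-gap set $E$, and $\kappa$ is the quasimomentum of every finite-gap potential with spectrum $E$. These potentials are quasi-periodic, their mean is zero by our normalization, and their Dirichlet data can be chosen freely.

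The largest height $H$ of a finite comb satisfies
\begin{equation}\label{eq:H}
 H^2\le C\sum_m\ell(u_m)
\end{equation}
with an absolute constant. To see this let $h_m=H$ and $p=u_m+H+2iH$. Then $Y(p)\ge2H^2$ by Lemma \ref{lem:tools}(a). The harmonic measure at $p$ of the union of the slits is at least that of the slit $m$ in the quadrant $u_m+Q$, which is an absolute constant. Now apply Lemma \ref{lem:tools}(b).

\begin{prp}\label{prp:finite}
For finite $S$ and any numbers $\ell_m\ge0$, $m\in S$, there is a finite comb with these gap lengths.
\end{prp}

\begin{proof}
Write $Y_h$ and $\ell_m(h)$ for the objects belonging to $h\in[0,\infty)^S$. If $h\le h'$, then Lemma \ref{lem:tools}(a),(c) give $\Delta Y_{h'}\le\Delta Y_h$ outside the comb of $h$. So raising one slit does not increase the other lengths. Comparison with $h=0$ also shows that the continuous part of $\nu$ is at most $2u\,du$.

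If $\max_m|h_m-h'_m|\le\varepsilon$, then $Y_h(\cdot-i\varepsilon)\le Y_{h'}\le Y_h(\cdot+i\varepsilon)$. Hence $\nu$ depends vaguely continuously on $h$. In view of the bound on its continuous part, each $\ell_m(h)$ is continuous.

The set $\{h:\ell_m(h)\le\ell_m\text{ for all }m\in S\}$ contains $0$ and is compact by \eqref{eq:H}. Choose $h$ in this set with maximal $\sum h_m$. If we had $\ell_m(h)<\ell_m$ for some $m$, we could raise this slit a little without leaving the set.
\end{proof}

\subsection{From Lengths to Heights}
We first estimate how small $Y$ can become between tall slits.

\begin{lem}\label{lem:chain}
Consider a comb with $H:=\sup h<\infty$. Let $0<r\le1$, $u_0\ge r$ and $v_0\ge0$ be such that $h\le v_0$ on $(u_0-r,u_0+r)$. For $v>v_0$ let $J(v)$ be the component of $\{u>0:h(u)<v\}$ containing $u_0$. Then, with absolute constants,
\[
 Y\big(u_0+i(v_0+r/2)\big)\ge c\,r^{C}\exp\Big(-C\int_{v_0}^{\max(H,v_0)}\frac{dv}{\min(1,|J(v)|)}\Big).
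\]
\end{lem}

\begin{proof}
Choose $n\ge0$ with $r/2<2^{-n}\le r$, and let $t_k:=\inf\{v>v_0:|J(v)|\ge2^{-k}\}$. Then $v_0=t_n\le\dots\le t_0\le\max(H,v_0)$. Since $J(v)$ increases with $v$, there are open intervals $I_n\subseteq\dots\subseteq I_0$ such that $I_n$ is centred at $u_0$, $|I_k|=2^{-k}$ and $I_k\times(t_k,\infty)\subseteq\Omega$. Let $p_k$ be the point at height $t_k+2^{-k}$ above the centre of $I_k$.

Go from $p_{k+1}$ vertically to the height of $p_k$ and then horizontally to $p_k$. This path keeps distance at least $2^{-k-2}$ from $\partial\Omega$. Harnack's inequality $|\nabla\log Y|\le2/\operatorname{dist}(\cdot,\partial\Omega)$ gives
\[
 |\log Y(p_k)-\log Y(p_{k+1})|\le C+C\,2^k(t_k-t_{k+1}),
\]
and we have $|J(v)|<2^{-k}$ for $t_{k+1}<v<t_k$. From $p_0$ we go vertically to the height $\max(H,v_0)+1$. This changes $\log Y$ by at most $C(\max(H,v_0)-t_0)$, and at the end point $Y\ge1$ by Lemma \ref{lem:tools}(a). Finally, $Y(p_n)$ is comparable to $Y(u_0+i(v_0+r/2))$. Summing these estimates proves the lemma.
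\end{proof}

The next proposition is the only step of the construction in which the number of frequencies matters.

\begin{prp}\label{prp:heights}
Let $a,A>0$, and assume that $d=2$ or that $A\le A_0(\omega,a)$ for a suitable $A_0>0$. There is $b=b(\omega,a,A)>0$ such that every finite comb with $\ell(u_m)\le Ae^{-a|m|}$ for all $m$ satisfies
\begin{equation}\label{eq:heights}
 h_m\le b^{-1}e^{-b|m|}\quad\text{for all }m.
\end{equation}
\end{prp}

\begin{proof}
By \eqref{eq:H} we have $H\le H_0:=C(A\sum_{m\in\M} e^{-a|m|})^{1/2}$. For $0<v\le H$ put
\[
 N(v):=\max\{|m|:h_m\ge v\},\qquad I(v):=\int_v^H\frac{dt}{\delta(N(t))}.
\]
Fix $v$, choose $m$ with $h_m\ge v$ and $|m|=N(v)=:N$, and let $r=\min(v,\delta(N))$. Every other slit $n$ above $(u_m-r,u_m+r)$ has $|n|>N$ and hence height less than $v$. So Lemma \ref{lem:chain} applies with $u_0=u_m$ and $v_0=h_m$. For $h_m<t\le H$ each end point of $J(t)$ is $0$, $\infty$, or a label $u_n$ with $|n|\le N(t)$. Thus $|J(t)|\ge\delta(N(t))$, and
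\[
 Y(p)\ge c\,r^Ce^{-CI(v)}\quad\text{for }p=u_m+i(h_m+r/2).
\]
The open disc of radius $r$ around the tip of the slit $m$ lies in $Q$ and meets only slits with $|n|\ge N$. The harmonic measure of these slits at $p$ is therefore at least that of the slit $m$ within this disc, which is an absolute constant. By Lemma \ref{lem:tools}(b),
\[
 c\,r^Ce^{-CI(v)}\le\sum_{|n|\ge N}\ell(u_n)\le A\,C(a,d)\,e^{-aN/2}.
\]
Since $\log(1/r)\le\log^+(1/v)+\tau\log N+C$, we obtain
\begin{equation}\label{eq:N}
 N(v)\le C_1\big(1+\log^+(1/v)+I(v)\big),
\end{equation}
where $C_1\ge1$ depends only on $\omega$, $a$ and $\max(A,1)$.

We insert \eqref{eq:N} into the definition of $I$. Let
\[
 B:=\int_0^{H_0}\frac{dt}{\delta\big(2C_1(1+\log^+(1/t))\big)},\qquad
 Z(v):=1+B+\int_v^H\frac{dt}{\delta\big(2C_1(1+I(t))\big)}.
\]
The number $B$ is finite by the Diophantine condition. As $\delta$ is monotone, \eqref{eq:N} gives $1+I\le Z$, and hence $-Z'\le1/\delta(2C_1Z)$ almost everywhere. Integration yields
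\begin{equation}\label{eq:osgood}
 \int_{1+B}^{Z(v)}\delta(2C_1s)\,ds\le H_0 .
\end{equation}

1.\ Case: $d=2$. Let $q_j$ be the continued fraction denominators of $\omega_2/\omega_1$. For $0<|n|<q_j$ we have $|\langle n,\omega\rangle|\ge|\omega_1|/(2q_j)$. Hence $\limsup_{t\to\infty}t\delta(t)>0$, and the monotone function $\delta$ is not integrable. So \eqref{eq:osgood} bounds $Z$ in terms of $\omega,a,A$.

2.\ Case: $A$ is small. As $A\downarrow0$ the constant $C_1$ stays fixed, while $H_0$ and $B$ tend to zero. Once $B\le1$ and $H_0<\int_2^3\delta(2C_1s)\,ds$, we get $Z\le3$.

In both cases $I$ is bounded. Now \eqref{eq:N} with $v=h_m$ gives $|m|\le C(1+\log^+(1/h_m))$ whenever $h_m>0$. Together with $h_m\le H_0$ this proves \eqref{eq:heights}.
\end{proof}

\subsection{Uniform Analyticity}
To pass to the limit we need bounds on finite-gap potentials that do not depend on the number of gaps. As is customary for surfaces of infinite genus, cf.\ \cite{FKT03}, we obtain them from a lower bound on the period matrix.

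\begin{prp}\label{prp:theta}
For $b>0$ there are $s,C>0$, depending only on $\omega$ and $b$, with the following property. Every finite-gap potential whose comb satisfies \eqref{eq:heights} is of the form $F(\omega x)$, where $F:\T^d\to\R$ extends holomorphically to $\{\max_j|\Im\theta_j|<s\}$ with $|F|\le C$.
\end{prp}

\begin{proof}
Let $S$ index the open gaps. On the hyperelliptic surface of $E$ take as $\mathfrak a_m$ the real oval over the gap $m$, and as $\mathfrak b_m$ a loop around the bands to its left. Let $\zeta_m$ be the holomorphic differentials with $\oint_{\mathfrak a_n}\zeta_m=\delta_{mn}$. They are real on the gaps and imaginary on the bands. We orient the cycles so that, on a fixed copy of $\C_+$, the integral of $\zeta_m$ over the gap $m$ is $1/2$. The period matrix is $iT$ with $T$ real and positive definite, and $\oint_{\mathfrak b_m}d\kappa=2\epsilon_mu_m$ with signs $\epsilon_m$. The Its--Matveev formula \cite{IM75,BBEIM94} states that
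\[
 V(x)=-2\frac{d^2}{dx^2}\log\vartheta\big(\xi+(\epsilon_mu_mx/\pi)_m\big),\qquad
 \vartheta(\xi):=\sum_{n\in\Z^S}e^{2\pi i\,n\cdot\xi-\pi\,n\cdot Tn},
\]
for some $\xi\in\R^S$. There is no additive constant since $V$ has mean zero. So we may take
\[
 F=-2(\omega\cdot\nabla)^2\log\Theta,\qquad\Theta(\theta):=\vartheta\big(\xi+(\epsilon_m\langle m,\theta\rangle/2\pi)_m\big).
\]
By Cauchy's estimates it suffices to bound $|\Theta|$ from above in a fixed strip and $\vartheta$ from below on $\R^S$.

\emph{An energy inequality.} Let $n\in\R^S$, let $d\Psi=\sum n_m\zeta_m$ on $\C_+$, and put $f=2\Im\Psi$. The surface consists of four half-planes, so the Riemann bilinear relation gives $\iint_{\C_+}|\nabla f|^2=n\cdot Tn$. Let $\varphi$ be a Lipschitz function with compact support in $\overline Q$ which vanishes on the imaginary axis and is constant on each slit. On the bands $\partial_yf=2\Re\Psi'$ vanishes, and its integral over the gap $m$ is $n_m$. Green's formula for $f$ and $\varphi\circ\kappa$, the Cauchy--Schwarz inequality and conformal invariance now give
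\begin{equation}\label{eq:energy}
 \Big(\sum_{m\in S}n_m\varphi(u_m)\Big)^2\le(n\cdot Tn)\iint_Q|\nabla\varphi|^2 .
\end{equation}

\emph{Test functions.} Let $R_m=e^{-b|m|/4}$. For all but finitely many $m\in\M$ we have $R_m\le\delta(8|m|)/3$ and $b^{-1}e^{-b|m|}\le R_m^2$. For such $m$ put
\[
 \varphi_m(u+iv):=\frac1{\log(1/R_m)}\,\log^+\frac{R_m}{\max(|u-u_m|,\,v,\,R_m^2)} .
\]
A slit $k$ meeting the support of $\varphi_m$ has $|k|\ge|m|$ and thus height at most $R_m^2$. So $\varphi_m$ is constant on every slit. For the remaining $m$ let $\varphi_m=\chi_m(u)\chi(v)$ with Lipschitz cutoffs taking values in $[0,1]$. Here $\chi$ has compact support and equals $1$ on $[0,1/b]$, while $\chi_m(u_m)=1$ and $\chi_m$ vanishes for $|u-u_m|\ge\delta(8|m|)/3$. These functions are constant on every slit as well. None of the $\varphi_m$ depends on the comb.

Let $m\ne k$ and $|m|\le|k|$. By the definition of $\delta$ we have $\varphi_k(u_m)=0$, and the supports of $\varphi_m$ and $\varphi_k$ are disjoint unless $|k|>8|m|$. Order $S$ by increasing $|m|$. Then the matrix $P_{km}:=\varphi_m(u_k)$ is lower triangular with unit diagonal. For fixed $k$ the norms of the indices $m$ with $P_{km}\neq0$ grow by factors larger than $8$, so
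\begin{equation}\label{eq:rows}
 \sum_{m\ne k}|m|P_{km}\le|k|/2 .
\end{equation}

Direct computation gives $\|\nabla\varphi_m\|_2^2\le C/|m|$, $\|\nabla\varphi_m\|_\infty\le CR_m^{-2}$ and $\|\nabla\varphi_m\|_1\le CR_m$. For $|k|>8|m|$ the scalar product of $\nabla\varphi_m$ and $\nabla\varphi_k$ thus has modulus at most $Ce^{-b|k|/8}$. Hence the Gram matrix of the functions $|m|^{1/2}\nabla\varphi_m$ is the sum of a bounded diagonal matrix and a Hilbert--Schmidt matrix. We apply \eqref{eq:energy} to $\sum t_m\varphi_m$ and find $\Lambda=\Lambda(\omega,b)$ such that
\begin{equation}\label{eq:T}
 (n\cdot Pt)^2\le\Lambda\,(n\cdot Tn)\sum_{m\in S}t_m^2/|m|\qquad\text{for all }n,t\in\R^S .
\end{equation}

\emph{The upper bound.} For $n\in\Z^S$ put $\|n\|:=\sum|m||n_m|$ and $t_m=|m|\operatorname{sign}n_m$. Then $n\cdot Pt\ge\|n\|/2$ by \eqref{eq:rows}, and $\sum t_m^2/|m|\le\|n\|$ because $n$ is integral. So $n\cdot Tn\ge\|n\|/(4\Lambda)$. For $\max_j|\Im\theta_j|\le1/(4\Lambda)$ it follows that
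\[
 |\Theta(\theta)|\le\sum_{n\in\Z^S}e^{-\|n\|/(4\Lambda)}\le\prod_{m\in\M}\ \sum_{j\in\Z}e^{-|j||m|/(4\Lambda)}<\infty .
\]

\emph{The lower bound.} The choice $t_m=|m|(P^\top n)_m$ in \eqref{eq:T} shows that
\[
 T\ge T_0:=P\operatorname{diag}(|m|/\Lambda)P^\top.
\]
The function $\vartheta$ is the density, modulo $\Z^S$, of a centred Gaussian vector with covariance $T/2\pi$. It is therefore an average of translates of the corresponding density for $T_0$. The latter belongs to the vector $PX$, where the $X_m$ are independent centred Gaussian variables with variances $|m|/(2\pi\Lambda)$. Given the variables preceding $X_m$, the coordinate $(PX)_m$ is a translate of $X_m$. Its conditional density modulo $1$ is thus at least
\[
 c_m:=\min_{x\in\R}\sum_{j\in\Z}e^{2\pi ijx-\pi j^2|m|/\Lambda}\in(0,1].
\]
Since $1-c_m\le Ce^{-\pi|m|/\Lambda}$, we conclude that $\vartheta\ge\prod_{m\in\M}c_m>0$.
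\end{proof}

\subsection{Infinitely Many Gaps}
Let $(\ell_m)$ be as in Theorem \ref{thm:main}. By Proposition \ref{prp:finite} there is a finite comb with lengths $\ell_m$ for $|m|\le N$ and no other gaps. Let $V_N$ be any finite-gap potential with this comb.

\begin{theorem}\label{thm:existence}
A subsequence of $(V_N)$ converges uniformly to a potential $V(x)=F(\omega x)$ with $F$ real analytic. This potential has gap lengths $(\ell_m)$, its spectrum $E$ is homogeneous, and $L=0$ on $E$.
\end{theorem}

\begin{proof}
The first claim follows from Propositions \ref{prp:heights} and \ref{prp:theta} and Montel's theorem. By (Q3) the end points of $\rho_N^{-1}(u)$ converge to those of $\rho^{-1}(u)$ for every $u>0$. So $V$ has the required gap lengths.

Remove from $Q$ the slits of heights $b^{-1}e^{-b|m|}$, $m\in\M$. The resulting domain is contained in the combs of all $V_N$. By (Q3) and Carath\'eodory's kernel theorem it is contained in the comb of $V$. Hence $h(u_m)\le b^{-1}e^{-b|m|}$, and $h$ vanishes elsewhere.

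Next we show that $\rho$ is H\"older continuous. A slit of height at least $v$ has $|m|\le N^*(v):=1+b^{-1}\log^+(1/(bv))$, and $\int_0^{1/b}dv/\delta(N^*(v))$ is finite. Let $r$ be small and let $U\subseteq(0,\infty)$ be an open interval of length $4r$. As $\delta(N^*(r))>4r$, at most one slit above $U$ has height $r$ or more. So $h\le r$ on some interval $(u_0-r,u_0+r)\subseteq U$, and Lemma \ref{lem:chain} gives $Y(u_0+3ir/2)\ge cr^C$. At this point the harmonic measure of the part of $\partial\Omega$ above $U$ is at least that of the base of the half-strip $(u_0-r,u_0+r)\times(0,\infty)$. Lemma \ref{lem:tools}(b) yields $\nu(U)\ge cr^C$. Hence there is $\beta\in(0,1)$ such that
\[
 |\rho(x)-\rho(x')|\le C|x-x'|^\beta\quad\text{whenever $|x-x'|$ is small.}
\]
By Privalov's theorem the conjugate function $L$ is continuous. It vanishes at all points of $E$ where $\rho$ is neither zero nor a label. These points are dense in $E$, so $L=0$ on $E$.

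Homogeneity now follows as in \cite{LYZZ17}. Let $x\in E$, let $\varepsilon$ be small, and count $(-\infty,\min E)$ as a gap with $m=0$. The labels of the gaps meeting $(x-\varepsilon,x+\varepsilon)$ differ by at most $C\varepsilon^\beta$. With at most one exception these gaps therefore have $|m|\ge c\varepsilon^{-\beta/\tau}$, and their total length is at most $\varepsilon/2$. The exceptional gap lies on one side of $x$. Thus $|E\cap(x-\varepsilon,x+\varepsilon)|\ge\varepsilon/2$. As $\sum\ell_m<\infty$, a bound of this form extends to all $\varepsilon>0$.
\end{proof}

\section{Uniqueness}\label{s:uniqueness}
We now compare two arbitrary combs. This will show that the potentials of Theorem \ref{thm:existence} exhaust the set $\mathcal I$.

\subsection{The Loynes Argument for Combs}
\begin{proof}[Proof of Theorem \ref{thm:unique}]
The function $M:=\max(Y,\tilde Y)$ is continuous and subharmonic. Let $\mu$ be the projection to the $u$-axis of the restriction of $\Delta M$ to $\{u>0\}$. Above a level $u$ with $h(u)\ge\tilde h(u)$, the measure $\Delta\tilde Y$ is carried by points at which $M=\tilde Y=0$. Lemma \ref{lem:tools}(c) and the symmetric argument give
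\begin{equation}\label{eq:loynes}
 \mu\ge\tilde\nu\ \text{ on }\{h\ge\tilde h\},\qquad \mu\ge\nu\ \text{ on }\{h\le\tilde h\}.
\end{equation}

For $u>0$ put
\[
 D(u):=\int_0^\infty(M-Y)(u+iv)\,dv,\qquad\tilde D(u):=\int_0^\infty(M-\tilde Y)(u+iv)\,dv .
\]
By \eqref{eq:decay} and dominated convergence these nonnegative functions are bounded and continuous, and they tend to $0$ as $u\downarrow0$. Test $\Delta(M-Y)$ against $\varphi(u)\chi(v/R)$, where $0\le\varphi\in C_c^\infty(0,\infty)$ and $\chi$ is an even smooth cutoff which equals $1$ near $0$ and is nonincreasing on $[0,\infty)$. The term containing $\chi''$ is $O(R^{-2})$. Letting $R\to\infty$ we see that $\mu$ is locally finite and that, as distributions on $(0,\infty)$,
\begin{equation}\label{eq:second}
 D''=\mu-\nu,\qquad\text{and likewise}\qquad\tilde D''=\mu-\tilde\nu .
\end{equation}

Denote continuous parts of measures by a superscript $c$. The preimage of $\{\tilde\ell=0,\ \tilde h>0\}$ under $\tilde\rho$ is contained in the null set $\{x\in\tilde E:\tilde L(x)>0\}$. So $\tilde\nu^c$ is carried by $\{\tilde h=0\}$.

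(i) On $K:=\{h<\tilde h\}$ the measure $\tilde\nu$ is purely atomic, so $\tilde\nu\le\nu\le\mu$ there. Off $K$ we have $\tilde\nu\le\mu$ by \eqref{eq:loynes}. Thus $\tilde D$ is convex. A bounded convex function on $(0,\infty)$ is nonincreasing, so $\tilde D=0$. This means $Y\le\tilde Y$, and hence $h\ge\tilde h$.

(ii) Now $\nu^c$ is carried by $\{h=0\}$ as well. By \eqref{eq:loynes} we have $\mu^c\ge\nu^c\vee\tilde\nu^c$ and $\mu(\{u\})\ge\min(\ell(u),\tilde\ell(u))$. Let $\sigma$ be the atomic measure with masses $|\ell(u)-\tilde\ell(u)|$. We may assume that its total mass $\|\sigma\|$ is finite. By \eqref{eq:second} the function
\[
 \Phi(u):=D(u)+\tilde D(u)+\int(u-t)^+\,\sigma(dt)
\]
satisfies $\Phi''=2\mu-\nu-\tilde\nu+\sigma\ge|\nu^c-\tilde\nu^c|$. So $\Phi$ is convex. It is nonnegative, $\Phi(0+)=0$, and $\Phi(u)/u\to\|\sigma\|$ as $u\to\infty$. Its slope therefore lies in $[0,\|\sigma\|]$, and $|\nu^c-\tilde\nu^c|$ has total mass at most $\|\sigma\|$. Adding the atoms proves the estimate.

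If $\sigma=0$, then $\Phi=0$ and $Y=\tilde Y$. So $\kappa^{-1}-\tilde\kappa^{-1}$ is a real constant, which is zero by Lemma \ref{lem:asymptotics}. Hence $\kappa=\tilde\kappa$.
\end{proof}

\subsection{The Isospectral Set}\label{s:iso}
The diagonal Green function at the origin, $1/(w_--w_+)$, is strictly increasing on each gap. Let $\lambda$ be the point of the closed gap such that this function is negative to the left of $\lambda$ and positive to the right. If $\lambda$ is an interior point, it is a Dirichlet eigenvalue on exactly one of the half-lines $\R_\pm$, and we record the sign. For each gap these data range over a circle. Together they form the \emph{Dirichlet data} of $V$.

\begin{theorem}[\cite{SY95,GY06}]\label{thm:SY}
Let $E$ be a homogeneous closed set obtained by removing gaps of finite total length from a half-line $[E_0,\infty)$. Consider the bounded continuous functions $V$ with spectrum $E$ such that $w_+=\overline{w_-}$ at the origin for almost every energy in $E$. The Dirichlet data map this class bijectively onto the product of the circles, and all its members have purely absolutely continuous spectrum.
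\end{theorem}

An almost periodic potential with $L=0$ almost everywhere on $E$ satisfies this condition on $w_\pm$. Kotani \cite{Ko84} proved this for almost every element of the hull, and it extends to every element by \cite{Re07}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:existence} the set $\mathcal I$ is not empty. By Theorem \ref{thm:unique} all its members have the same $E$ and $L$. So $E$ is homogeneous, $L=0$ on $E$, and $\mathcal I$ is contained in the class of Theorem \ref{thm:SY}. This proves (ii) and shows that the Dirichlet data are injective on $\mathcal I$.

Let Dirichlet data for $E$ be given. For $|m|\le N$ the gap $m$ of $V_N$ has the same length as that of $E$. We can therefore choose $V_N$ so that its Dirichlet points have the given signs and the given distances from the left edges. Let $V\in\mathcal I$ be a limit as in Theorem \ref{thm:existence}. Uniform convergence of potentials implies convergence of the gap edges, of the Green functions inside the gaps, and of the spectra on both half-lines. Hence $V$ has the given data.

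So the Dirichlet data are bijective on $\mathcal I$, and every member of $\mathcal I$ is such a limit. This proves (i). The reflection $x\mapsto-x$ preserves $\mathcal I$, fixes the Dirichlet points and reverses their signs. Thus $V$ is even if and only if all its Dirichlet points are gap edges, which completes (iii).
\end{proof}

\subsection{An Example}\label{s:example}
It remains to show that large gaps can prevent the heights from decaying. We begin with a converse to Lemma \ref{lem:chain}.

\begin{lem}\label{lem:shield}
Let $0<\alpha<u<\beta\le B$ and $w:=\beta-\alpha$. Assume that $\ell(u)>0$ and that $h(\alpha),h(\beta)\ge t$ for some $t\in(0,2]$. Then, with an absolute constant $C$,
\[
 h(u)\ge t-w\Big(1+\log^+\frac{CB}{\ell(u)}\Big).
\]
\end{lem}

\begin{proof}
We may assume $h(u)\le t-w$. In the rectangle $(\alpha,\beta)\times(0,t)$ the subharmonic function $Y$ is at most $4B$, and it vanishes on the base and on both vertical sides. By the maximum principle,
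\[
 Y(u'+iv)\le8B\,e^{(v-t)/w}\cos\frac{u'-(\alpha+\beta)/2}{w}
\]
in this rectangle. Let $Y_1$ equal $Y$ above $(\alpha,\beta)$ and zero elsewhere. This function is subharmonic in $\{v<t\}$. Choose a smooth $\chi(v)\ge 0$ which equals $1$ for $v\le h(u)$, vanishes for $v\ge h(u)+w/2$, and satisfies $|\chi''|\le Cw^{-2}$. Then
\[
 \ell(u)\le\int\chi\,d(\Delta Y_1)=\iint Y_1\chi''\le CB\,e^{(h(u)-t)/w}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $s_k:=\min\{u_n:n\in\M,\ |n|\le2^k\}$. This sequence is nonincreasing, and $s_k\le C2^{-k(d-1)}$ by the pigeonhole principle. Fix a label $\alpha$ and put $B=\alpha+1$. Each $\alpha+s_k$ is a label whose index has norm at most $C2^k$.

Let $A\ge1$ and $s_k\le1$. If $h(\alpha),h(\alpha+s_k)\ge t$ with $t\in(0,2]$, then
\begin{equation}\label{eq:drop}
 h(\alpha+s_{k+1})\ge t-C_2\,2^{-k(d-1-\gamma)},
\end{equation}
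where $C_2$ depends neither on $A$ nor on the potential. This is trivial if $s_{k+1}=s_k$, and otherwise it is Lemma \ref{lem:shield} with $\beta=\alpha+s_k$. Since $\gamma<d-1$, we can choose $k_0$ such that $s_{k_0}\le1$ and the losses in \eqref{eq:drop} for $k\ge k_0$ add up to at most $1$.

By Lemma \ref{lem:tools}(a) the mass of $\Delta Y$ on $[0,B]\times[0,2]$ is bounded in terms of $B$ alone. The same bound then holds for $\ell(u)$ whenever $u\le B$ and $h(u)\le2$. For large $A$ we must therefore have $h(\alpha)>2$ and $h(\alpha+s_{k_0})>2$. By induction, \eqref{eq:drop} gives $h(\alpha+s_k)\ge1$ for all $k\ge k_0$.

So there are energies $x_k$ with $\rho(x_k)=\alpha+s_k$ and $L(x_k)\ge1$. They converge to the right end point $x$ of $\rho^{-1}(\alpha)$, which belongs to $E$. Upper semicontinuity gives $L(x)\ge1$.
\end{proof}

\end{document}
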